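# Springer fibres are paved by affine spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Springer fibre of a reductive group in good characteristic has a paving by affine spaces. This problem goes back to De Concini, Lusztig and Procesi, and type $E_8$ had remained open. More generally, we pave all Hessenberg varieties of the exceptional groups. The proof uses no computer calculation.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $\Bbbk$ whose characteristic is zero or good for $G$. Let $B$ be a Borel subgroup. For $\xi\in\mathfrak g$ and a $B$-stable subspace $H\subset\mathfrak g$, put
$$\mathcal B(\xi,H)=\{gB\in G/B:\ \mathrm{Ad}(g^{-1})\xi\in H\}.$$
For nilpotent $e$, the variety $\mathcal B(e,\mathfrak b)$ is the Springer fibre. A variety is *paved* if it has a finite filtration by closed subsets whose successive differences are affine spaces.

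The motivic Springer theory of Eberhardt and Stroppel [ES] requires the fibres of a Springer-type map to have pure Tate motives, their condition (PT). For quivers they deduce this from pavings. For the Springer resolution, pavings were not known in general, and they use instead the motivic calculation of [E].

### Previous results

- De Concini, Lusztig and Procesi [DLP] paved the Springer fibres of classical groups; see [J, Theorem 11.22] for good characteristic. For exceptional groups over $\mathbb C$ they proved the homological consequences of a paving.
- Pavings are known in types $G_2$, $F_4$ and $E_6$; see [Sp], [X].
- De Concini and Maffei [DM] paved the Springer fibres of type $E_7$. I recall that their preprint also announces partial results in $E_8$, with one orbit excluded. Nothing below depends on [DM].
- For $H$ inside the nilradical of $\mathfrak b$, pavings are due to Fresse [F] in classical types and to Xue [X] in all types except $E_7$ and $E_8$.
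- For $H\supset\mathfrak b$, Precup [P] treated elements whose nilpotent part is regular in a Levi subalgebra.

### New results

**Theorem A.** *Let $G$ be simple of exceptional type. If $\xi$ is nilpotent, or if $H\supset\mathfrak b$, then $\mathcal B(\xi,H)$ is paved.*

A Springer fibre is the product of Springer fibres for the simple factors. Together with the classical case, this gives:

**Corollary B.** *Every Springer fibre of every connected reductive group in good characteristic is paved.*

A paved projective variety has pure Tate motive. So (PT) holds for the Springer resolution in every good characteristic. This removes the bound $\operatorname{char}\Bbbk>3(h+1)$, with $h$ the Coxeter number, imposed for exceptional groups in [E] and [ES, §5].

### Method

The reduction in §3 to certain smooth projective varieties $X_U$ is that of [DLP]. The hard orbit is $E_8(a_7)$. It corresponds to a generic four-dimensional space of alternating forms in five variables, familiar from the parametrization of quintic algebras [WY].

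We single out one form of rank two in this space. The remaining data amount to a pencil of conics. Every $X_U$ then breaks into bundles over a short list of varieties attached to the pencil (§§4–5). The other orbits are treated in §6.

## 2. Tools

Varieties are reduced. A *partition* always means a finite partition that can be ordered so that its initial unions are closed. Any partition into finitely many orbits of an algebraic group has this property. It keeps the property if the orbits in a locally closed stable subset are merged.

An *affine bundle* is a Zariski locally trivial fibration in affine spaces. A *projective bundle* is the projectivization of a vector bundle. We use three standard facts.

**(T1)** A variety partitioned into paved varieties is paved. Products and connected components of paved varieties are paved. So are affine and projective bundles over a paved variety, since they are trivial over each cell by [BCW] and the Quillen–Suslin theorem.

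**(T2)** Smooth projective rational curves and surfaces are paved (compare [X]). Indeed, $\mathbb P^2$ and the Hirzebruch surfaces are paved. Blowing up a point replaces the cell containing it by $\mathbb P^1$, by $\mathbb A^1\sqcup\mathbb A^1$, or by a line bundle over $\mathbb P^1$.

**(T3)** [BB] Let $\mathbb G_m$ act on a smooth quasi-projective variety so that all limits at $0$ exist. The attracting sets partition it into affine bundles over the components of the fixed locus, which is smooth. In particular this applies, through a generic cocharacter, to a torus acting along the fibres of a projective morphism.

A *chain* is a sequence of vector spaces with a linear map, in either direction, between consecutive terms.

**Lemma 2.1.** *Consider a chain of vector bundles on a paved variety $Y$, all of whose fibres are isomorphic as chains. Let $X$ be a closed subvariety of a product of flag bundles of its terms, defined by conditions invariant under isomorphisms of chains. If $X$ is smooth, it is paved.*

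*Proof.* A chain is a direct sum of chains whose terms have dimension at most one. Rescaling the summands gives a torus with finitely many fixed flags.

The automorphism group of a chain is the unit group of a finite-dimensional algebra. It is therefore an extension of a product of general linear groups by a smooth connected unipotent group. Our family comes from a torsor under this group, so it is trivial Zariski locally and over every cell of $Y$. Thus the fibre of $X\to Y$ is smooth, and it is paved by (T3). Apply (T1). ∎

Below, *multilinear* means of degree at most one in each projective variable.

**Lemma 2.2.** *Let $X$ be a smooth irreducible component of a closed set $Z$ of one of the following kinds. Then $X$ is paved.*

*(a) $Z$ lies in a product of at most three projective lines. It is defined by multilinear equations, at most one of which involves three variables.*

*(b) $Z$ lies in a fibre product of at most three $\mathbb P^1$-bundles over $\mathbb P^1$, with fibre variables $(x,y,z)$. Locally on the base it is defined by multilinear equations. At most one involves both $x$ and $y$, at most one involves both $y$ and $z$, and none involves both $x$ and $z$.*

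*Proof.* (a) We may assume there are three variables. A component of a multilinear hypersurface is rational. If $X$ is a curve, some nonzero equation omits a variable. Then $X\subset C\times\mathbb P^1$ for a smooth rational curve $C$. The other equations are linear in the last variable, so $X$ is a fibre or a section. Use (T2).

(b) If $X$ lies over a point, use (a). Otherwise work over the function field of the base. There a nonzero bilinear equation either factors into linear equations or defines the graph of an isomorphism. So the generic fibre of $X$ is isomorphic to $(\mathbb P^1)^r$.

For $r\le1$ use (T2), and for $r=3$ use (T1). If $r=2$ and $X$ is not the whole fibre product, its generic fibre is defined by one equation that omits a variable. Then $X$ is a $\mathbb P^1$-bundle over a smooth projective rational surface. ∎

**Lemma 2.3.** *The blow-up of a $\mathbb P^1$-bundle over $\mathbb A^n$ along a section over a coordinate hyperplane is paved. For $n=2$, so is its blow-up along two disjoint sections over the two axes.*

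*Proof.* The bundle can be trivialized so that the first section is $0$ and the second is $\infty$. For one section, pull back an adapted basis from the hyperplane. For two, choose adapted basis matrices $g_1(s),g_2(t)$ on the axes with $g_1(0)=g_2(0)=1$, and use $g_1(s)g_2(t)$.

Now $\mathbb G_m$ acts fibrewise on the blow-up. Its fixed components are copies of the base and of the hyperplanes. Apply (T3). ∎

## 3. Reduction to distinguished orbits

Let $e$ be a distinguished nilpotent element for a simple factor of a Levi subgroup of an exceptional group. An associated cocharacter grades the Lie algebra of this factor as $\bigoplus\mathfrak g_i$. Let $L$ be the centralizer of the cocharacter and $B_L$ a Borel subgroup of $L$.

Then $e$ lies in the open $L$-orbit in $\mathfrak g_2$, and $[\mathfrak g_0,e]=\mathfrak g_2$ [J, §5]. Hence, for a $B_L$-stable subspace $U\subset\mathfrak g_2$, the variety
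$$X_U=\{gB_L\in L/B_L:\ g^{-1}e\in U\}$$
is empty or smooth of codimension $\dim\mathfrak g_2/U$. (In type $A$ the group $L$ is a torus, so $X_U$ is at most a point and these facts are not needed.)

**Theorem 3.1.** *All these varieties $X_U$ are paved.*

**Proof that Theorem 3.1 implies Theorem A.** We may take $G$ simply connected, since the central isogenies involved are separable.

First let $\xi=e$ be nilpotent, and allow $G$ to be any Levi subgroup of an exceptional group. We follow [DLP, §3]. Choose a maximal torus $T_0$ of the centralizer of $e$. Then $e$ is distinguished for $Z_G(T_0)$. Choose an associated cocharacter $\lambda$ in the derived group of $Z_G(T_0)$. Its parabolic subgroup $P\subset G$ satisfies $[\mathfrak p,e]=\mathfrak g_{\ge2}$ [J, §5].

For $y=gB$ write $H_y=\mathrm{Ad}(g)H$. On each $P$-orbit in $G/B$, the element $e$ is a section of the bundle with fibres $\mathfrak g_{\ge2}/(\mathfrak g_{\ge2}\cap H_y)$. It is transverse to zero because $[\mathfrak p,e]=\mathfrak g_{\ge2}$. So the intersection of $\mathcal B(e,H)$ with the orbit is smooth, and $\lambda$ contracts it to a smooth projective fixed locus.

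Apply (T3) to $\lambda$ and then to $T_0$. The common fixed locus is a disjoint union of products of varieties $X_U$ for the simple factors of $Z_G(T_0)$. Thus $\mathcal B(e,H)$ is paved.

Now let $H\supset\mathfrak b$, and let $\xi=\xi_s+e$ be the Jordan decomposition. We argue as in [P]. The centralizer $G'$ of $\xi_s$ is a Levi subgroup. Choose a cocharacter $\mu$ with centralizer $G'$, and let $\mathfrak n$ be the nilradical of its parabolic.

On each orbit of this parabolic, the limit map sends $\mathcal B(\xi,H)$ to a variety $\mathcal B_{G'}(e,H')$, which is paved. Over this variety, the equations form a section of $\mathfrak n/(\mathfrak n\cap H_y)$. This section is transverse to zero along the fibres, since $[\mathfrak n,\xi]=\mathfrak n$. So the preimage of each cell is smooth, and (T3) applies. ∎

We use the list of distinguished orbits in [C, §5.9], which is valid in good characteristic [J, §4].

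Suppose first that $L/B_L=(\mathbb P^1)^m$ with $m\le2$. Only curves in $\mathbb P^1\times\mathbb P^1$ need attention. Such a curve has degree at most one in a variable belonging to a long root, and in the list there always is such a variable. So its components are rational.

This covers types $A_n$, $B_2$, $B_3$, $C_3$, $D_n$ for $n\le7$, and $G_2$. It also covers the regular, $(a_1)$ and $(a_2)$ orbits of $F_4$ and $E_n$. There remain $F_4(a_3)$, $E_8(a_7)$, and the orbits listed in §6. From now on $\operatorname{char}\Bbbk\ne2,3$.

## 4. Varieties attached to a pencil of conics

Let $\dim K=3$ and $\dim Q=2$. Let $q\mapsto s_q$ be a linear map from $Q$ to the symmetric bilinear forms on $K$. Assume that the pencil of conics $C_q\subset\mathbb P(K)$ has exactly four base points. Then three members are singular. Each is a pair of lines, each line contains two base points, and the nodes are not base points.

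We use the same letter for a nonzero vector and the point it spans. Fix a volume form $\det$ on $K$. Put $W=K\oplus Q$, and for $w=f+q\in W$ define
$$b_w(y,z)=s_q(y,z)+\det(y,f,z)\qquad(y,z\in K).$$
As $f$ varies, $b_w$ runs through all bilinear forms with symmetric part $s_q$.

### 4.1. Pairs of points on a conic

The surface $S=\{(q,k):k\in C_q\}$ is the blow-up of $\mathbb P(K)$ at the base points. For a base point $p$, put
$$S_p=\{(q,k)\in S:k\ne p\},\qquad S_p^\circ=\{(q,k)\in S:s_q(p,k)\ne0\}.$$

If $k$ is a smooth point of $C_q$, projection from $k$ identifies $\{x\in C_q:s_q(k,x)\ne0\}$ with the affine line of non-tangent lines through $k$. This works in families. Thus $S_p^\circ$ is an $\mathbb A^1$-bundle over $\mathbb P(Q)$. Its complement in $S_p$ consists of three affine lines, so $S_p$ is paved.

Put
$$M=\{(q,k,x):k,x\in C_q,\ k\ne x\}.$$
Fix a base point $p$. Write each singular conic as $\ell\cup\ell'$, with $p\in\ell$ and node $n$. Define the following subsets of $M$. Those involving $\ell,\ell'$ are taken over all three singular conics.

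| Subset | Conditions | Structure of each component |
|---|---|---|
| $M_1$ | $s_q(p,k)\ne0,\ s_q(k,x)\ne0$ | $\mathbb A^1$-bundle over $S_p^\circ$ |
| $M_2$ | $k\in\ell'\setminus n,\ x\in\ell'$ | $\mathbb A^2$ |
| $M_3$ | $k\in\ell\setminus p,\ x\in\ell'\setminus n$ | $\mathbb A^2$ |
| $M_4$ | $k=p,\ s_q(p,x)\ne0$ | $S_p^\circ$ |
| $M_5$ | $k,x\in\ell$ | $\mathbb A^1$-bundle over $\mathbb P^1$ |

These sets are disjoint and cover $M$, and $M_i$ is open in $M_i\cup\dots\cup M_5$. So $M$ is paved.

Let $\Delta=\{s_q(k,x)=0\}\subset M$. This is the locus where $k$ and $x$ lie on a common line of $C_q$.

We define *admissible modifications* $M^j$ of $M$, with closed subsets $\Delta^j\cong\Delta$. Start from $(M^0,\Delta^0)=(M,\Delta)$. Then $M^j$ is a subvariety of a $\mathbb P^1$-bundle over $M^{j-1}$ that has a distinguished section $\mu=0$. Locally $M^j$ is defined by one equation
$$\lambda g+\mu\varphi=0,\tag{1}$$
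subject to two requirements:

- the zero set of $g$ is $\Delta^{j-1}$;
- the zero set $\Gamma^j$ of $\varphi$ on $\Delta^{j-1}\cong\Delta$ is either $\{x\text{ is a node}\}$ or $\{k\text{ is a base point}\}$.

We put $\Delta^j=M^j\cap\{\mu=0\}$.

**Lemma 4.1.** *Admissible modifications of $M$ are paved.*

*Proof.* The sets $M_1,M_3,M_4$ miss every $\Gamma^i$, so $M^j\to M$ is an isomorphism over them.

Let $Y$ be $M_2$ or $M_5$. Then $Y\subset\Delta$, and $Y\cap\Gamma^i$ is a disjoint union of affine lines. By (1), the preimage in $M^i$ of $Y\subset\Delta^{i-1}$ consists of a closed copy of $Y$ in $\Delta^i$ and an $\mathbb A^1$-bundle over $Y\cap\Gamma^i$. The later modifications do not change this bundle. By induction, the preimage of $Y$ in $M^j$ is paved. ∎

### 4.2. The varieties $N$ and $R$

For $(q,k,x)\in M$ there is a unique $w\in W$ above $q$ such that $b=b_w$ satisfies
$$b(x,K)=b(K,k)=0.$$
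Indeed, in a basis $k,x,z$ these equations determine the three entries of the alternating part. Note that $b(y,x)=2s_q(y,x)$ and $b(k,y)=2s_q(k,y)$.

Let $N$ be the variety of tuples $(q,k,x,K_2,K_2')$, where $(q,k,x)\in M$ and $K_2,K_2'\subset K$ are two-dimensional subspaces with
$$k\in K_2,\qquad x\in K_2',\qquad b(K_2',K_2)=0.$$
Put $N_x=\{x\in K_2\}$, $N_k=\{k\in K_2'\}$ and $N^\circ=N\setminus N_k$. Transposing $b$ gives an involution of $N$ that exchanges $k$ with $x$ and $N_k$ with $N_x$.

Let $R$ be the variety of points of $N$ together with subspaces $\langle w\rangle\subset W_2\subset W_3\subset W$, of the indicated dimensions, such that $W_3\cap K=\langle k\rangle$ and
$$b_{w'}(K_2',k)=0\ \ (w'\in W_3),\qquad b_{w'}(x,K_2)=0\ \ (w'\in W_2).\tag{2}$$

**Proposition 4.2.** *The varieties $N_x$, $N_k$, $N^\circ$, $N$, $N_k\cap\{k\text{ is a base point}\}$ and $R$ are paved.*

*Proof.* On $N_x$ we have $K_2=\langle k,x\rangle$. Writing $K_2'=\langle x,\lambda k+\mu z\rangle$, the equation of $N$ becomes
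$$\lambda s_q(x,k)+\mu s_q(x,z)=0.$$
So $N_x$ is an admissible modification $M^1$, with $\Gamma^1=\{x\text{ is a node}\}$. Hence $N_x\cong N_k$ is paved.

On $N_k\cap\{k=p\}$ we have $K_2'=\langle p,x\rangle$, and $K_2$ is the tangent line at $p$. This variety is $S_p$, which is paved.

It remains to pave $N^\circ$ and $R$. Write $W_3=\langle w,k,w'\rangle$ with $w'=f'+q'$, where $q,q'$ is a basis of $Q$. As $f'$ runs through $K/k$, the functional $b_{w'}(\cdot,k)$ runs bijectively through the functionals taking the value $s_{q'}(k,k)$ at $k$. So the first condition in (2) determines $W_3$ over $N^\circ$. Over $N_k$ it forces $k$ to be a base point, and then leaves an affine line of choices.

With $K_2=\langle k,y\rangle$ and $W_2=\langle w,uw'+vk\rangle$, the second condition in (2) is
$$u\,b_{w'}(x,y)+v\det(x,k,y)=0.\tag{3}$$
This determines $W_2$ unless $x\in K_2$ and $x$ is a base point.

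*The part of $R$ over $N_k$.* We may assume $k=p$. Over $S_p^\circ$ we have $x\notin K_2$, and we get an $\mathbb A^1$-bundle. Over $x\in\ell\setminus p$, equation (3) reads $u\,s_{q'}(x,x)=0$. Its solutions, with the choice of $W_3$, form a closed $\mathbb A^2$ where $u=0$ and another $\mathbb A^2$ where $u\ne0$. So this part is paved.

*The variety $N^\circ$ and the part of $R$ over it.* Let $M_i'$ be $M_i$ with $k$ and $x$ exchanged. We pave the preimages of these sets.

**Over $Y=M_1'$ or $M_4'$.** Here $s_q(k,x)\ne0$. Let $z$ span the $s_q$-orthogonal of $\langle k,x\rangle$. Then $s_q(z,z)=0$ exactly when $C_q$ is singular. Write
$$K_2'=\langle x,z+\tau k\rangle,\qquad K_2=\langle k,\lambda x+\mu z\rangle,$$
and add a multiple of $k$ to $w'$ so that $b_{w'}(x,z)=0$. The equation of $N$ and equation (3) become
$$2\tau\lambda\,s_q(k,x)+\mu\,s_q(z,z)=0,\qquad u\lambda\,s_{q'}(x,x)+v\mu\det(x,k,z)=0.$$
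Let $Y_{\rm sing}\subset Y$ be the locus where $C_q$ is singular, and $Y_{\rm base}$ the locus where $x$ is a base point.

- In $N^\circ$, the loci $\lambda\ne0$ and $\lambda=0$ are $\mathbb A^1$-bundles over $Y$ and $Y_{\rm sing}$. Their fibre coordinates are $\mu/\lambda$ and $\tau$.
- In $R$, the loci $\{\lambda v\ne0\}$, $\{\lambda\ne0,\ v=0\}$ and $\{\lambda=0\}$ are $\mathbb A^1$-bundles over $Y$, $Y_{\rm base}$ and $Y_{\rm sing}$. Their fibre coordinates are $u/v$, $\mu/\lambda$ and $\tau$.

For $Y=M_1'$, both $Y_{\rm sing}$ and $Y_{\rm base}$ consist of three copies of $\mathbb A^2$. For $Y=M_4'$, the first consists of three affine lines and the second equals $Y$. All of these are paved.

**Over $M_2'$, and over $M_5'\cap\{x\ne n\}$.** Both bases are paved. Here $\langle k,x\rangle$ is the tangent line at the smooth point $x$. Since $k\notin K_2'$, we get $b(K_2',x)\ne0$. So $K_2$ is determined by $K_2'$ and does not contain $x$. Both $N^\circ$ and $R$ restrict to $\mathbb A^1$-bundles.

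**Over $M_5'\cap\{x=n\}$.** The base consists of affine lines $k\in\ell\setminus n$. Since $n$ is not a base point, $R$ and $N^\circ$ agree here. The form $b$ has rank one, and the equation of $N$ says that $K_2=\ell$ or $K_2'=\ell'$. The loci $K_2=\ell$ and $K_2\ne\ell$ in $N^\circ$ are both $\mathbb A^1$-bundles.

**Over $M_3'$.** Here $x\in\ell\setminus p$ and $k\in\ell'\setminus n$. Again $b$ has rank one, and the equation says that $K_2=\ell'$ or $K_2'=\ell$.

The locus $K_2=\ell'$ in $N^\circ$ is an $\mathbb A^1$-bundle, and (3) determines $W_2$ on it. On its complement, $K_2'=\ell$ and $K_2=\langle k,y\rangle$ with $y\in\ell\setminus n$. For each singular conic this is an $\mathbb A^3$ with coordinates $(k,x,y)$.

The function $\det(x,k,y)$ vanishes simply on $x=y$. On that divisor, $b_{w'}(x,x)=s_{q'}(x,x)$ vanishes only at the second base point $p'\in\ell$, and it does so simply. Hence (3) defines the blow-up of $\mathbb A^3$ along the line $x=y=p'$, which is paved. ∎

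### 4.3. Pairs of flags

Let $O$ be a $\mathrm{GL}(K)$-orbit of pairs of complete flags $(K_\bullet,K'_\bullet)$. Let $d=(d_1,d_2,d_3)$ be weakly decreasing, with entries in $\{0,1,2,3\}$.

Take a basis $\epsilon_1,\epsilon_2,\epsilon_3$ adapted to both flags, in orders prescribed by $O$. The conditions $b(K'_{d_i},K_i)=0$ on a bilinear form $b$ say that $b(\epsilon_i,\epsilon_j)=0$ for $(i,j)$ in a set $D$. This set is the Young diagram of $d$ with rows and columns permuted. Therefore
$$(i,j),(i',j')\in D\ \Longrightarrow\ (i,j')\in D\ \text{ or }\ (i',j)\in D.\tag{4}$$

Put $\Sigma=D\cap D^{\sf T}$. A symmetric form is the symmetric part of such a $b$ if and only if it vanishes on $\Sigma$. The possible $b$ then form an affine space whose dimension depends only on $D$.

Let $d'\le d$ be a second such triple, giving $\Sigma'\subset\Sigma$. Define
$$Z(O,d,d')=\{(q,K_\bullet,K'_\bullet)\in\mathbb P(Q)\times O:\ s_q|_\Sigma=0,\ \ s_{q'}|_{\Sigma'}=0\text{ for all }q'\in Q\}.$$
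Call $(O,d)$ *bad* if $d=(3,2,1)$ and the pairs in $O$ satisfy $K_1\ne K_1'$ and $K_2\ne K_2'$.

**Proposition 4.3.** *If $(O,d)$ is not bad, then $Z(O,d,d')$ is paved.*

*Proof.* Assume that $Z=Z(O,d,d')$ is nonempty. View $\Sigma$ and $\Sigma'$ as graphs with loops on $\{1,2,3\}$. By (4), every edge has a loop at one of its ends. The conics have no common tangent at a base point, so $\Sigma'$ consists of loops. Call their vertices *marked*. The corresponding $\epsilon_i$ are base points.

If $13,23\in\Sigma$ and $33\notin\Sigma$, then (4) gives $11,12,22\in\Sigma$. This is impossible, since $s_q$ has rank at least two. Up to relabelling, $\Sigma$ is therefore one of the graphs in the table below, or $\{11,22,33\}$, or $\{11,22,13\}$.

The last two graphs are bad. To see this, use that the rows of $D$ are nested.

- For $\{11,22,33\}$, the rows are nonempty and pairwise distinct, so they have sizes $3,2,1$.
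- For $\{11,22,13\}$, we may transpose so that $(1,2)\in D$ and $(2,1)\notin D$. The rows are then $\{1,2,3\}$, $\{2\}$ and $\{1,2\}$.

In both cases $d=(3,2,1)$. For this $d$, the equality $K_1=K_1'$ would give two edges in $\Sigma$, and $K_2=K_2'$ would give an edge joining two loops. Neither occurs, so $(O,d)$ is bad.

Now consider the group of changes of basis that preserve both systems of equations. It contains the stabilizer of the pair of flags, which is connected and solvable. Enlarge this stabilizer to a Borel subgroup $J$ of the group. Then $Z$ is an affine bundle over the variety $Z_J\subset\mathbb P(Q)\times\mathrm{GL}_3/J$ defined by the same equations.

Up to isomorphism, $Z_J$ does not depend on $J$, because Borel subgroups are conjugate. The substitutions $\epsilon_j\mapsto\epsilon_j+t\epsilon_i$ lie in the group exactly when $j$ is unmarked and $jl\in\Sigma$ implies $il\in\Sigma$. This gives the following components of $Z_J$.

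| $\Sigma$ | No vertex marked | Some vertex marked |
|---|---|---|
| $\emptyset$ | $\mathbb P^1\times\mathrm{Fl}(K)$ | does not occur |
| $11$ | $\mathbb P^1$-bundle over $S$ | $\mathbb P^1\times\mathbb P^1$ |
| $11,12$ | $S$ blown up at the three nodes | $\mathbb P^1$ |
| $11,12,13$ | $\mathbb P^1$ | empty |
| $11,22$ | $M$ | $S_p$ or $\mathbb P^1$ |
| $11,12,22$ | $\mathbb P^1$ | point |
| $11,12,22,33$ | $\mathbb P^1\times\mathbb A^1$ | $\mathbb P^1$, $\mathbb A^1$ or point |
| $11,12,13,22$, with or without $33$ | point | point |

For example, the third row parametrizes a point of $C_q$ with a tangent line. The sixth parametrizes a line contained in $C_q$ with a point on it, and the seventh adds a point of $C_q$ off that line. Every entry is paved. ∎

For $F_4(a_3)$, the space $\mathfrak g_2$ is the space of pencils of conics. Each $X_U$ is $Z(O,d,d')$ with $O$ the diagonal, so it is paved.

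## 5. The orbit $E_8(a_7)$

Here $L$ has type $A_3+A_4$, and $\mathfrak g_2=\operatorname{Hom}(A,\Lambda^2W^*)$ with $\dim A=4$ and $\dim W=5$. We use the generic element $e$ to view $A$ as a space of alternating forms on $W$. The varieties $X_U$ are
$$X_h=\{(A_\bullet,W_\bullet):\ a(W_i,W_j)=0\text{ for all }a\in A_{h_{ij}},\ 1\le i<j\le5\},$$
where $h_{ij}\in\{0,\dots,4\}$ is weakly decreasing in each index. Put $h_{ji}=h_{ij}$.

### Step 1. A normal form

The forms of rank two have codimension three in $\Lambda^2W^*$, so $A$ contains one. The variety of pairs $(e,[\omega])$, with $[\omega]\in\mathbb P(A)$ and $e(\omega)$ of rank two, is irreducible of dimension $40=\dim\mathfrak g_2$. Its part over the open orbit is therefore a single orbit, with finite fibres. So $\mathbb P(A)$ contains finitely many points $[\omega]$ of rank two, and each pair $(e,[\omega])$ is generic.

Fix any such $\omega$, and put $K=\ker\omega$. By genericity, restriction identifies $A/\omega$ with $\Lambda^2K^*$. We identify the latter with $K$ by $y\mapsto\det(y,\cdot,\cdot)$.

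Choose a complement $Q$ of $K$ in $W$. Let $a_y\in A$ be the lift of $y\in K$ that vanishes on $\Lambda^2Q$. For $q\in Q$, consider the bilinear form $(y,z)\mapsto a_y(q,z)$ on $K$. Replacing $q$ by $q+f$, with $f\in K$, adds $\det(y,f,z)$ to it. So we can choose $Q$ to make all these forms symmetric; call them $s_q$.

Every pencil arises in this way from some pair $(e,[\omega])$. By genericity, ours has exactly four base points. In the notation of §4,
$$a_y(w,z)=b_w(y,z),\qquad \omega(w,z)=0\qquad(w\in W,\ y,z\in K).\tag{5}$$

### Step 2. The choice of $\omega$

Define $\gamma_0$ by the first applicable rule:
$$\gamma_0=1\ \text{ if }h_{25}>0\text{ or }h_{34}>0;\qquad \gamma_0=2\ \text{ if }h_{24}\ge2;\qquad \gamma_0=3\ \text{ if }h_{23}\ge3;\qquad \gamma_0=4\ \text{ otherwise}.$$
At every point of $X_h$, the space $A_{\gamma_0}$ contains a form of rank two. This is clear for $\gamma_0=4$. In the other cases:

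- A nonzero form with $a(W_2,W)=0$ or $a(W_3,W_4)=0$ has rank two.
- If $h_{24}\ge2$, some nonzero $a\in A_2$ also vanishes on $\Lambda^2(W_4/W_2)$, hence on $\Lambda^2W_4$.
- If $h_{23}\ge3$, then $A_3$ maps to $\operatorname{Hom}(W_3,(W/W_3)^*)$. The locus of rank at most one there has codimension two. So some nonzero $a\in A_3$ has a kernel of dimension at least two.

Since $X_h$ is smooth, each of its components is a connected component of $X_h\cap\{\omega\in A_{\gamma_0}\}$ for one of the finitely many $[\omega]$. It suffices to pave this closed subset for an arbitrary $\omega$ of rank two.

### Step 3. The strata

Given $W_\bullet$, let $\alpha<\beta$ be the indices at which $W_i\cap K$ does not grow, and let $n_1<n_2<n_3$ be the other indices. Put $K_i=W_{n_i}\cap K$, and let $q$ be the image of $W_\alpha$ in $Q$.

Given $A_\bullet$, let $\gamma$ be the least index with $\omega\in A_\gamma$, and let $K'_\bullet$ be the induced flag in $A/\omega=K$. We only need $\gamma\le\gamma_0$.

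Fixing $\alpha,\beta,\gamma$ and the orbit $O$ of $(K_\bullet,K'_\bullet)$ defines a *stratum* of $\mathrm{Fl}(A)\times\mathrm{Fl}(W)$. The strata are the orbits of the subgroup of $\mathrm{GL}(A)\times\mathrm{GL}(W)$ preserving $\langle\omega\rangle$, $K$ and the identification $A/\omega=K$.

Put $\bar h_{ij}=h_{ij}$ if $h_{ij}<\gamma$, and $\bar h_{ij}=h_{ij}-1$ otherwise. The image of $A_{h_{ij}}$ in $K$ is $K'_{\bar h_{ij}}$. Define
$$d_i=\bar h_{\alpha n_i},\qquad d_i'=\bar h_{\beta n_i},\qquad r=(\bar h_{n_1n_2},\bar h_{n_1n_3},\bar h_{n_2n_3}).$$
These triples are weakly decreasing, and $d'\le d$.

Locally on $\mathbb P(Q)\times O$, choose a basis $q_1,q_2$ of $Q$ with $q=\langle q_1\rangle$, and a basis $y_1,y_2,y_3$ adapted to $K'_\bullet$. The remaining coordinates on the stratum are as follows.

- The flag $W_\bullet$ is given by vectors $w_1=f_1+q_1$ and $w_2=f_2+q_2$ in positions $\alpha$ and $\beta$, with $f_1\in K/K_{\alpha-1}$ and $f_2\in K/K_{\beta-2}$.
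- The flag $A_\bullet$ is given by the vectors $a_{y_j}+c_j\omega$ for $j<\gamma$, with $c_j\in\Bbbk$.

Evaluate the conditions of $X_h$ on pairs of basis vectors, using (5). The pair $(w_1,w_2)$ requires $h_{\alpha\beta}<\gamma$. It then determines $c_j$ for $j\le h_{\alpha\beta}$, since $\omega(w_1,w_2)\ne0$. Pairs inside $K$ give
$$K'_{r_1}\subset K_2,\qquad K'_{r_2}\subset K_1,\qquad K'_{r_3}=0.\tag{6}$$
These conditions depend only on $O$. The remaining pairs give
$$b_{w_1}(K'_{d_i},K_i)=0,\qquad b_{w_2}(K'_{d_i'},K_i)=0\qquad(i=1,2,3).\tag{7}$$
Given (6), the equations (7) do not depend on the representatives of $f_1$ and $f_2$.

By §4.3, the intersection of $X_h$ with a stratum is thus empty or an affine bundle over $Z(O,d,d')$. By Proposition 4.3 it is paved unless $(O,d)$ is bad.

### Step 4. The bad strata

Suppose that a bad stratum meets $X_h$, so that $d=(3,2,1)$. By (6), $r$ is $(0,0,0)$ or $(1,0,0)$. Also $\alpha=1$, because otherwise $n_1=1$ and $r_1\ge d_2=2$.

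Since $\gamma\le\gamma_0$, each of $h_{25},h_{34},h_{24},h_{23}$ that is smaller than $\gamma$ is at most $0,0,1,2$ respectively. Now $h_{\beta n_i}\le h_{1\beta}<\gamma$. This gives:

| $\beta$ | $d'$ | Upper bound for $d'$ | $r_1$ |
|---|---|---|---|
| 2 | $(h_{23},h_{24},h_{25})$ | $(2,1,0)$ | $h_{34}=0$ |
| 3 | $(h_{23},h_{34},h_{35})$ | $(2,0,0)$ | $h_{24}$ |
| 4 | $(h_{24},h_{34},h_{45})$ | $(1,0,0)$ | $\bar h_{23}$ |
| 5 | $(h_{25},h_{35},h_{45})$ | $(0,0,0)$ | $\bar h_{23}$ |

Keep $\alpha,\beta,\gamma$ fixed, and merge all strata on which $k=K_1$ differs from $x=K_1'$. The equations for $w_1$ in (7) say precisely that $(q,k,x,K_2,K_2')\in N$ and $w_1=w$. Condition (6) is vacuous if $r_1=0$, and cuts out $N_x$ if $r_1=1$. Now solve the equations for $w_2$.

- If $d'\le(1,0,0)$, there is at most the equation $b_{w_2}(x,k)=0$. It determines one coordinate of $f_2$. We obtain an affine bundle over $N$ or $N_x$.
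- If $r_1=0$ and $d'=(2,0,0)$, the equation is $b_{w_2}(K_2',k)=0$. As in §4.2, we obtain affine bundles over $N^\circ$ and over $N_k\cap\{k\text{ is a base point}\}$.
- If $r_1=0$ and $d'=(1,1,0)$, transpose the preceding case.

These are paved by Proposition 4.2. The table leaves two possibilities: $\beta=2$ with $d'=(2,1,0)$, and $\beta=3$ with $d'=(2,0,0)$ and $r_1=1$. In both,
$$h_{14}=h_{23}=2,\qquad h_{15}=h_{24}=1,\qquad h_{25}=h_{34}=0,\qquad h_{12}\in\{3,4\},\qquad h_{13}\in\{2,3\}.$$
So only four functions $h$ remain.

### Step 5. The four remaining varieties

For each of them we give a locally closed union of strata that contains all bad strata meeting $X_h$. We then pave its intersection $\Omega$ with $X_h$. Step 3 handles the other strata.

**The case $(h_{12},h_{13})=(3,3)$.** Here $d=(3,2,1)$ forces $\gamma=4$ and $\beta\le3$. Define $\Omega$ by $\alpha=1$, $\beta\le3$ and $\gamma=4$.

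Write $W_1=\langle w\rangle$ and $W_3=\langle w,k,w'\rangle$ with $k=K_1$. Then $W_4=W_3+K_2$. Put $x=K_1'$.

The condition from $h_{13}=3$ says that $b_w(K,k)=0$ and $A_3=\{a:a(w,w')=0\}$. So $A_\bullet$ is determined by $W_\bullet$ and $K'_\bullet$. The conditions from $h_{14}=2$ and $h_{15}=1$ say that $b_w(K_2',K_2)=0$ and $b_w(x,K)=0$. The conditions from $h_{23}=2$ and $h_{24}=1$ are exactly (2).

If $k=x$, these equations make $k$ both a node and a base point, which is impossible. Hence $\Omega\cong R$, which is paved.

**The cases $(h_{12},h_{13})=(3,2),(4,2),(4,3)$.** Define $\Omega$ by
$$\alpha=1,\qquad \beta\ge3,\qquad \gamma\ge2,\qquad K_1\ne K_1',$$
and require also $\gamma=4$ if $h_{12}=3$. These conditions hold on every bad stratum meeting $X_h$. For $h_{12}=3$ this follows from $d_1=3$, and for $h_{12}=4$ it follows from $1\le h_{1\beta}<\gamma$.

On $\Omega$, write $W_1=\langle w\rangle$, $W_2=\langle w,k\rangle$ and $A_1=\langle a\rangle$, where $a\equiv a_x$ modulo $\omega$. Every form in $A$ vanishes on $W_2$. For $h_{12}=3$ this holds because both $\omega$ and $A_3$ vanish there.

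Together with $a(w,W)=0$, this says that $(q,k,x)\in M$, and it determines $w$ and $a$. The functional $a(k,\cdot)$ restricts to $\det(x,k,\cdot)\ne0$ on $K$. So the condition from $h_{24}=1$ forces
$$W_4=\ker a(k,\cdot)=\langle w,k,x,w'\rangle,\qquad w'=f'+q',\qquad\omega(w,w')\ne0.$$
We now choose $A_2$, $W_3$ and $A_3$, in this order.

1. Write $A_2=\langle a,a'\rangle$. The condition is $a'(w,w')=a'(w,x)=0$. The first equation shows that $\omega\notin A_2$, and determines $A_2$ from its image $K_2'=\langle x,y\rangle$. The second is $s_q(x,y)=0$. We obtain the admissible modification $M^1=N_x$, with $\Delta^1=\{k\in K_2'\}$.

2. Write $W_3=W_2+\langle w''\rangle$ with $w''=\lambda x+\mu w'$. The condition from $h_{23}=2$ is
$$\lambda\det(y,x,k)+\mu\,b_{w'}(y,k)=0.$$
The first coefficient vanishes exactly on $\Delta^1$. There we can take $y=k$, and the second coefficient becomes $s_{q'}(k,k)$. This vanishes exactly when $k$ is a base point. We obtain an admissible modification $M^2$, with $\Delta^2=\{x\in W_3\}$.

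3. If $h_{13}=2$, the space $A_3\supset A_2$ is arbitrary, except that $\omega\notin A_3$ when $h_{12}=3$. So $\Omega$ is a $\mathbb P^1$-bundle or an $\mathbb A^1$-bundle over $M^2$. If $h_{13}=3$, write $A_3=A_2+\langle\lambda'\omega+\mu'a_z\rangle$ with $z\notin K_2'$. The condition is
$$\lambda'\omega(w,w'')+\mu'a_z(w,w'')=0.$$
The first coefficient vanishes exactly on $\Delta^2$. There $w''=x$, and the second coefficient is $2s_q(x,z)$. This vanishes exactly when $x$ is a node. So $\Omega$ is an admissible modification $M^3$.

By Lemma 4.1, $\Omega$ is paved. This proves Theorem 3.1 for $E_8(a_7)$.

## 6. The other orbits of type $E$

In the remaining cases the branch node has label $2$. Up to one-dimensional summands of $\mathfrak g_2$, which impose either no condition or an impossible one, $e$ consists of the following generic data:

- a trilinear form $t$ on $V\times V'\times V''$, with $\dim V=2$;
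- a subspace $D\subset V''$;
- a line $b_*\subset V'$ if $\dim V'=2$;
- a line $d_*\subset D$ in the case $E_8(a_4)$.

| Orbits | Nodes labelled $0$ (Bourbaki) | $\dim V',\ \dim V''$ | $\dim D$ |
|---|---|---|---|
| $E_6(a_3),E_7(a_3),E_8(a_3)$ | 2, 3, 5 | 2, 2 | 1 |
| $E_8(a_4)$ | 2, 3, 5, 7 | 2, 2 | 2 |
| $E_7(a_4),E_8(b_4)$ | 2, 3, 5, 6 | 2, 3 | 1 |
| $E_8(a_5)$ | 2, 3, 5, 6, 8 | 2, 3 | 2 |
| $E_7(a_5),E_8(b_5)$ | 1, 2, 3, 5, 6 | 3, 3 | 1 |
| $E_8(a_6)$ | 1, 2, 3, 5, 6, 8 | 3, 3 | 2 |
| $E_8(b_6)$ | 1, 2, 3, 5, 6, 7 | 3, 4 | 1 |

A point of $X=X_U$ consists of a line $a\subset V$, complete flags $B_\bullet$ in $V'$ and $C_\bullet$ in $V''$, and a line $D_1\subset D$. Write $b=B_1$ and $c=C_1$.

The defining conditions have the form $t(a,B_i,C_j)=0$ or $t(V,B_i,C_j)=0$, together with some of the incidences $D_1\subset C_i$, $D\subset C_j$, $b=b_*$ and $D_1=d_*$. We count a condition as imposed whenever it is contained in an imposed one. Recall that $X$ is smooth. We assume it is nonempty.

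### 6.1. Dimensions $(2,2)$

The line $D_1$ is fixed, free, or equal to $c$. After eliminating it, Lemma 2.2(a) applies to $(a,b,c)$.

### 6.2. Dimensions $(2,3)$

We may identify $t$ with the multiplication map $V\otimes V\to S^2V=(V'')^*$.

If $t(V,b,c)=0$ is imposed, then $b$ determines $c$. Lemma 2.2(b) applies with base $b$ and variables $(a,C_2,D_1)$. Here we use that $t(a,V',C_2)=0$ is impossible. If $t(a,V',c)=0$ is imposed, exchange $a$ and $b$.

Otherwise the only conditions on $t$ have the form $t(a,b,C_j)=0$. If $b=b_*$ is imposed, apply Lemma 2.1 to the chain $D\to V''\to V^*$. If not, a maximal torus of $\mathrm{SL}(V)$ preserves the generic line or plane $D$. It acts on $X$ with finitely many fixed points, and (T3) applies.

### 6.3. Dimensions $(3,3)$

In suitable coordinates,
$$t=a_1b_1c_1+a_2b_2c_2+(a_1+a_2)b_3c_3,$$
and $D$ is in general position with respect to the coordinate subspaces. Four cases cover all possibilities.

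**(i) $t(V,b,c)=0$ is not imposed.** Then $X\to\mathbb P(V)$ is defined by the chains $D\to V''\to(V')^*$, whose second map is $t(a,\cdot,\cdot)$. Their type is constant outside three points. Choose another point as $\infty$. Its fibre is smooth, and is paved by Lemma 2.1.

The composite $D\to(V')^*$ is injective for every $a$. So over $\mathbb A^1$ the chain $D=D=D$ splits off. Smith normal form splits the rest into chains with terms of rank at most one. Rescaling the summands gives a fibrewise torus action on $X|_{\mathbb A^1}$. Its fixed components are points and copies of $\mathbb A^1$. Apply (T3).

**(ii) $t(V,b,c)=0$ and $t(a,b,V'')=0$ are imposed.** On each component, $a$ and $b$ are constant and $c$ lies on a fixed projective line. Apply Lemma 2.2(b) with base $c$ and variables $(B_2,C_2,D_1)$. Here we use that $t(V,B_2,C_2)=0$ is impossible.

**(iii) $t(V,b,c)=0$ and $D_1=c$ are imposed.** The point $c\in\mathbb P(D)$ is not a coordinate point, so it determines $b$. Apply Lemma 2.2 with base $\mathbb P(D)$ and variables $(B_2,a,C_2)$. If $t(a,B_2,C_2)=0$ is imposed, then $t(a,\cdot,\cdot)$ is singular. In that case $a$ is constant on each component, and we use only the variables $B_2$ and $C_2$.

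**(iv) Neither $t(a,b,V'')=0$ nor $D_1=c$ is imposed.** Let $X'$ be the smooth variety defined by the conditions on $t$ alone. It maps by $C_2$ to the dual plane $\check{\mathbb P}^2$. Up to a factor $\mathbb P^1$, we have $X=X'\times_{\check{\mathbb P}^2}Y$. Here $Y$ is the plane, a general line, a general point, or the blow-up of the plane at a general point.

The conditions on $t$ involve only its restriction to $V\times V'\times C_2$. On the chart $C_2=\{c_3=uc_1+vc_2\}$, this restriction is
$$a_1b_1'c_1+a_2b_2'c_2+b_3(v\,a_1c_2+u\,a_2c_1),\qquad b_1'=b_1+ub_3,\quad b_2'=b_2+vb_3.$$
Give $(a_1,a_2)$ and $(c_1,c_2)$ the weights $(1,-1)$, and give $(b_1',b_2',b_3)$ the weights $(-2,2,0)$. This defines a fibrewise $\mathbb G_m$-action on $X'$ over the chart. Each fixed component maps isomorphically onto a coordinate subspace of the $(u,v)$-plane.

Partition $\check{\mathbb P}^2$ into this chart, an axis of a second such chart, and the origin of the third. Apply (T3) on each chart and pull back to $Y$. This partitions the fibre product into affine bundles over preimages in $Y$ of coordinate subspaces of charts. Each nonempty preimage is an affine space or the blow-up of $\mathbb A^2$ at a point. So $X$ is paved.

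### 6.4. Dimensions $(3,4)$: the orbit $E_8(b_6)$

Write $S^m=S^mV$. We may identify $t$ with the multiplication map $V\otimes S^2\to S^3=(V'')^*$. Let $\Pi=D^\perp\subset S^3$, and put $\Pi_a=\{b\in S^2:ab\in\Pi\}$.

By genericity, the pairing $V\times S^2\to S^3/\Pi$ has rank two, and its kernel in $S^2$ is spanned by a quadric $b_0$ with distinct roots. Thus $a\mapsto\Pi_a$ identifies $\mathbb P(V)$ with the pencil of planes containing $b_0$. Moreover, $\Pi_a\ne aV$ and $\Pi\ne aS^2$ for every $a$.

Put $E_j=C_{4-j}^\perp$. The conditions become
$$I_j\subset E_j\quad(j=1,2,3),\qquad E_i\subset\Pi\quad\text{for one }i\in\{0,1,2,3\}.$$
Here $I_j$ is a formal sum of some of the spaces $aB_m$ and $VB_m$, and it increases with $j$. By dimension,
$$I_1\in\{0,ab\},\qquad I_2\in\{0,\ ab,\ aB_2,\ Vb,\ aB_2+Vb\}.$$
Unique factorization gives three facts:

- $\dim(aB_2+Vb)=2$ if and only if $b=au$ and $B_2=uV$ for some $u\in V$;
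- $\dim VB_2=3$ if and only if $B_2=uV$ for some $u\in V$;
- $Vb\subset aS^2$ if and only if $a$ divides $b$.

**Case 1: $I_3\in\{0,ab,aB_2,aS^2\}$.** Apply Lemma 2.1 over $\mathbb P(V)$ to the chains $S^2\xrightarrow{a}S^3\to S^3/\Pi$.

**Case 2: $I_3=Vb$.** The plane $B_2$ varies freely in a $\mathbb P^1$-bundle, so we forget it. Over the paved base $\mathbb P(S^2)\setminus b_0$, apply Lemma 2.1 to $V\xrightarrow{b}S^3\to S^3/\Pi$. Over $b=b_0$, we have Schubert conditions on $E_\bullet$ relative to the flag $ab_0\subset Vb_0\subset\Pi$. The Schubert cells form affine bundles over $\mathbb P(V)$.

**Case 3: $I_2=aB_2+Vb$.** Then $b=au$, $B_2=uV$, $E_2=auV$ and $E_1=auv$. The space $E_3$ is determined or varies freely in a $\mathbb P^1$-bundle. The remaining conditions are among $a=u$, $a=v$, $auv\in\Pi$ and $auV\subset\Pi$. Apply Lemma 2.2(a).

From now on we exclude Case 3.

**Case 4: $I_3$ contains $VB_2$ or $aS^2+Vb$.** Then $E_3=uS^2$ and $b=uv$ for some $u,v\in V$, and $i\le2$. Write $E_j=uE_j'$. The condition involving $\Pi$ becomes $E_i'\subset\Pi_u$.

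Suppose $I_3=VB_2$. The other conditions are among $av\subset E_j'$, $aV=E_2'$ and $vV=E_2'$. None involves $u$. Let the maximal torus of $\mathrm{SL}(V)$ fixing $b_0$ act naturally on $a,v,E'_\bullet$, and on $u$ through the plane $\Pi_u$. It acts on $X$ with finitely many fixed points. Apply (T3).

Otherwise $u=a$. If $I_2=Vb$, then $E_2'=vV$ and $E_1'=vv'$, while $B_2$ is free or determined. Apply Lemma 2.2(a) to $(a,v,v')$. If $I_2\ne Vb$, all conditions are incidences among $B_\bullet$, $E'_\bullet$, $aV$ and $\Pi_a$. Apply Lemma 2.1 over $\mathbb P(V)$ to the chains $aV\to S^2\leftarrow\Pi_a$.

**Case 5: $I_3=aB_2+Vb$.** We use the following local observation. Let $\phi:\mathcal E\to\mathcal F$ be a map of rank two bundles on a smooth variety, whose determinant vanishes simply along a smooth divisor. Then $\{(l,l'):\phi(l)\subset l'\}$ is the blow-up of $\mathbb P(\mathcal F)$ along the section $\operatorname{im}\phi$ over that divisor. This follows by writing $\phi=\operatorname{diag}(1,\delta)$ locally.

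Let $Y=\{(a,b,B_2,E_3):aB_2+Vb\subset E_3\}$. Apply the observation to multiplication by $a$ from $S^2/b$ to $S^3/Vb$. It shows that $Y$ is the blow-up of the bundle $\mathbb P(S^3/Vb)$ over $\mathbb P(V)\times\mathbb P(S^2)$, along the section $E_3=aS^2$ over the divisor $\{a\mid b\}$.

*The open part $ab\notin\Pi$.* Here the pairs $(a,b)$ form an $\mathbb A^2$-bundle over $\mathbb P(V)$, in which $\{a\mid b\}$ is a subbundle of affine lines. So this part of $Y$ is paved by Lemma 2.3.

Over it we have $E_3=ab\oplus(E_3\cap\Pi)$, and $X$ is empty or an iterated projective bundle. This is clear for $i=0$. For $i\ge1$ and $I_2=0$, choose $E_i\subset E_3\cap\Pi$ first. For $i=1$ and $I_2\ne0$, choose $E_2$ first; then $E_1=E_2\cap\Pi$. All other possibilities are empty.

*The closed part $ab\in\Pi$.* Let $Y_1\subset Y$ be this locus, and put
$$Y_2=\{(y,E):y\in Y_1,\ ab\subset E\subset E_3\cap\Pi,\ \dim E=2\}.$$
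Partition the part of $X$ over $Y_1$ by the least $j$ with $ab\subset E_j$. Put $E=E_2$ if $j\le2$, and $E=E_1+ab$ if $j=3$.

Each nonempty piece is an iterated affine bundle over a variety of pairs $(y,E)$, with $y\in Y_1$ and $ab\subset E\subset E_3$, subject to some of the conditions $E=I_2$, $E\subset\Pi$ and $E_3=\Pi$. Such a variety is $Y_2$, or is a projective bundle, possibly of relative dimension zero, over one of
$$Y_1,\qquad Y_1\cap\{b=b_0\},\qquad Y_1\cap\{B_2=\Pi_a\},\qquad Y_1\cap\{E_3=\Pi\}.$$

The last of these is $\mathbb P(V)$. The middle two are themselves varieties $X_U$, with $I_1=ab$ and $i=2$, so they are smooth. Each is cut out over $\mathbb P(V)$ by one bilinear equation, in $(B_2,E_3)$ and in $(b,E_3)$ respectively. Lemma 2.2(b) applies.

It remains to pave $Y_1$ and $Y_2$. The ruled surface $F=\{(a,b):b\subset\Pi_a\}$ has the sections $\sigma_1=\{a\mid b\}$ and $\sigma_2=\{b=b_0\}$. They meet transversally, exactly over the two factors of $b_0$.

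The variety $Y_1$ is the blow-up of $\mathbb P(S^3/Vb)|_F$ along the section $E_3=aS^2$ over $\sigma_1$. Apply the observation to $\Pi/ab\to S^3/Vb$. It shows that $Y_2$ is obtained by also blowing up the section $E_3=\Pi$ over $\sigma_2$. The two centres are disjoint, since $\Pi\ne aS^2$.

Take one factor of $b_0$ as $\infty\in\mathbb P(V)$. Over it, $Y_1$ and $Y_2$ restrict to a ruled surface blown up at one or two points, which is paved.

Over the remaining $\mathbb A^1$, choose a coordinate $z$ vanishing at the other factor. Complete $b_0$ to a basis $b_0,b_1$ of $\Pi_a$ over $\Bbbk[z]$. The linear equation of $\sigma_1$ takes the value $z$ on $b_0$, after scaling. Its value on $b_1$ is nonzero at $z=0$. Subtracting a multiple of $b_0$ from $b_1$ and rescaling, we make this value $-1$.

In the chart $b=b_0+\tau b_1$, the curves $\sigma_1$ and $\sigma_2$ are then the lines $\tau=z$ and $\tau=0$. Lemma 2.3 paves $Y_1$ and $Y_2$ over this chart. The complementary affine line $b=b_1$ misses both curves, so $Y_1$ and $Y_2$ are $\mathbb P^1$-bundles over it.

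This completes the proof of Theorem 3.1, and hence of Theorem A and Corollary B. ∎
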